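\documentclass[reqno]{amsart}

\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newcommand{\tor}{\operatorname{Tor}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\spf}{\operatorname{Spf}}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\red}{\mathrm{red}}
\renewcommand{\H}{\operatorname{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mmm}{\mathfrak{m}}
\newcommand{\YYY}{\mathfrak{Y}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\renewcommand{\AA}{\mathbb{A}}
\renewcommand{\phi}{\varphi}
\renewcommand{\tilde}{\widetilde}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
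\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem*{assu}{Assumption}

\begin{document}
\title{Supports that do not lift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13D22, 13D10; Secondary 13A35, 13H15, 14B07, 14F20}
\keywords{Grothendieck's lifting problem, intersection multiplicity, lifting to characteristic zero, local fundamental group, Frobenius}

\begin{abstract}
Grothendieck's lifting problem asks whether modules over a regular local ring $Q/(f)$ lift to the regular local ring $Q$. Individual modules need not lift, but the application to Serre's intersection multiplicities requires only that every prime ideal define the support of some module that does. It is shown that this is false as well. In every characteristic $p$ there is a normal isolated singularity of dimension four such that no finite extension, no nilpotent thickening and no module with the same support lifts to characteristic zero. In dimension at most two, a lift of the support can always be found with the help of the Frobenius.
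\end{abstract}

\maketitle

\section{Introduction}
Let $(Q,\mmm)$ be a regular local ring and let $f\in\mmm\setminus\mmm^2$, so that $Q/(f)$ is again regular. A finitely generated $Q/(f)$-module $M$ \emph{lifts} to $Q$ if $M\cong N/fN$ for a finitely generated $Q$-module $N$ on which $f$ is a non-zerodivisor. In that case $\dim N=\dim M+1$, and the intersection multiplicity
\[
\chi(M,M')=\sum_i(-1)^i\length\tor_i(M,M')
\]
satisfies $\chi^{Q/(f)}(M,M')=\chi^Q(N,M')$ whenever $M\otimes M'$ has finite length. Serre~\cite{serre} proved his vanishing and positivity conjectures over unramified regular local rings, and every complete ramified one has the form $Q/(f)$ with $Q$ unramified. \emph{Grothendieck's lifting problem}, which asks whether every module lifts, was therefore a route to both conjectures.

Hochster~\cite{hochster} answered the question in the negative, even for modules of the form $Q/P$ with $P$ prime. For further obstructions and for weaker notions of lifting, see Buchsbaum and Eisenbud~\cite{be}, Dao~\cite{dao}, and KC and Soto Levins~\cite{kc}. Serre's conjectures have since been settled by other means: vanishing by Roberts~\cite{roberts} and by Gillet and Soul\'e~\cite{gs}, and positivity in~\cite{openai}, with further proofs by Ma~\cite{ma} and Lau~\cite{lau}.

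A module that does not lift is, however, no obstacle to Grothendieck's plan. Since $\chi$ is additive, induction on dimension shows that the plan needs only the following statement:
\begin{equation}\label{problem}
\begin{gathered}
\text{for every prime $P$ containing $f$, some $Q/(f)$-module}\\
\text{with support $V(P)$ lifts to $Q$.}
\end{gathered}
\end{equation}
Here one may thicken $Q/P$, pass to a finite extension and, in characteristic $p$, apply the Frobenius as often as one likes. For example, if $f=p$ and $Q/P$ has a finite extension that is a complete intersection with the same residue field, then \eqref{problem} holds for $P$. This covers the cones over Serre's non-liftable varieties~\cite{serrelift}. As far as I know, \eqref{problem} has remained undecided.

This paper shows that \eqref{problem} is false. Theorem~\ref{maintheo} provides, for each prime $p$, a complete normal local domain $R$ of characteristic $p$ and dimension $4$, with an isolated singularity, such that every complete local ring $S$ satisfies
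\[
(S/pS)_\red\text{ is a finite $R$-algebra}\quad\Longrightarrow\quad\dim S\leq 4 .
\]
A lift to characteristic zero of any finite extension or thickening of $R$ would have dimension $5$. Theorem~\ref{lifting} deduces that \eqref{problem} fails for $f=p$ in every dimension $\dim Q/P\geq4$, and that it fails with $Q/(f)$ ramified in every dimension $\dim Q/P\geq 5$. The failure persists in the rational Grothendieck groups of complexes with supports that underlie Halvorsen's study~\cite{halvorsen} of vanishing and the Frobenius; see Remark~\ref{grothendieck}. By Remark~\ref{projective}, there is also a smooth projective threefold of which no multiple is the specialization of an effective cycle in characteristic zero.

The closest earlier result is due to van Dobben de Bruyn~\cite{vdb}, who constructed a surface that is not dominated by any smooth proper variety with a smooth proper lift. Two ideas come from his paper: the line bundle on the cube of a supersingular curve used in Section~\ref{cone}, and the use of fibrations over curves to bring Hodge theory into play. His theorem does not apply to \eqref{problem}, since a lift of a support is local and may be arbitrarily singular, with a non-reduced special fiber. In particular, it comes with no projective variety in characteristic zero. The main step here is to find one. The top cohomology class of the punctured spectrum of $R$ comes from its fundamental group, and this forces the generic fiber of any lift to have a singular point that carries the class. The projective variety is an exceptional divisor over that point. This step is in the spirit of the topological obstructions to smoothing a cone~\cite{hartshorne}.

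The last section proves that, for $f=p$ and residue field $\overline{\FF}_p$, statement \eqref{problem} does hold when $\dim Q/P\leq2$. Dimension $3$ is left open.

\section{Notation}
Fix a prime $p$, let $k=\overline{\FF}_p$, and let $W$ be the ring of Witt vectors of $k$. Local rings are Noetherian, and modules over them are finitely generated. The punctured spectrum of a local ring $S$ is written $S^\circ$.

The letter $\ell$ stands for a prime different from $p$, and $\Lambda=\ZZ/\ell$. We fix an embedding $\QQ_\ell\subseteq\CC$. Cohomology of schemes is \'etale, cohomology of profinite groups is continuous, and Tate twists are trivialized and omitted. A \emph{torsor} on a scheme $Y$ under a profinite group $G$ is a compatible system of torsors under the finite quotients of $G$. It defines a morphism from the \'etale topos of $Y$ to the classifying topos $BG$, and hence homomorphisms of graded rings $\H^*(G,\ZZ/\ell^n)\to\H^*(Y,\ZZ/\ell^n)$.

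Besides the standard properties of \'etale cohomology, the following four results are used.

\begin{enumerate}
\item[(A)] \emph{The local Lefschetz theorem} \cite[Fundamental groups of schemes, Finite \'etale covers of punctured spectra, II and IV]{stacks}. Let $S$ be a complete normal local domain of dimension at least $4$, let $f$ be a non-zero element of its maximal ideal, and let $U_0=S^\circ\cap V(f)$. Then restriction is an equivalence
\[
\varinjlim_{U}\ \{\text{finite \'etale covers of }U\}\longrightarrow\{\text{finite \'etale covers of }U_0\},
\]
where $U$ runs through the open neighborhoods of $U_0$ in $S^\circ$.

\item[(B)] \emph{Absolute purity} \cite[Exp.~XVI]{ilo}. Let $(A,\mmm)$ be a strictly henselian regular local ring of dimension $d$ in which $\ell$ is invertible. Then $\H^i_\mmm(\spec A,\Lambda)$ is zero for $i\neq2d$, and for $i=2d$ it is free of rank one on the class of the closed point. If $F$ is a reduced divisor on a regular $\ZZ[1/\ell]$-scheme $Y$, then $\H^2_F(Y,\ZZ/\ell^n)$ is free on the classes $\cl(E)$ of the components $E$ of $F$.

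\item[(C)] \emph{Cohomological dimension} \cite[Exp.~XVIII$_A$]{ilo}. If $B$ is a strictly henselian local ring of dimension $d>0$ in which $\ell$ is invertible, then $B^\circ$ has $\ell$-cohomological dimension at most $2d-1$.

\item[(D)] \emph{Resolution and negativity} \cite{temkin}, \cite[\S2]{bmp}. Let $B$ be an excellent normal local domain of dimension at least $2$ containing $\QQ$. Every projective birational model of $\spec B$ is dominated by a regular one whose closed fiber is supported on a simple normal crossing divisor $F$. We call such a model a \emph{resolution} of $B$. A rational combination of components of $F$ that has degree zero on every curve in $F$ is zero.
\end{enumerate}

\section{A cone over three curves}\label{cone}
Let $C$ be the plane curve $x^{q+1}+y^{q+1}+z^{q+1}=0$ over $k$, where $q=p^2$. Its genus is $g=q(q-1)/2\geq 2$. Let $J$ be its Jacobian and let $V=\H^1(C,\QQ_\ell)$, with its symplectic form $\langle\,,\rangle$. The curve is maximal over $\FF_{q^2}$, so the Frobenius of that field acts on $V$ as a scalar. By Tate's theorem~\cite{tate}, the action on $V$ identifies $\End(J)\otimes\QQ_\ell$ with the opposite of the full algebra $\End(V)$, for every $\ell\neq p$. The Rosati involution $\dagger$ corresponds to taking adjoints.

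\begin{prop}\label{generic}
There is a $u\in\End(J)$ such that only scalars in $\End(J)\otimes\QQ$ commute with both $u$ and $u^\dagger$.
\end{prop}
\begin{proof}
The condition says that the linear map $w\mapsto([w,u],[w,u^\dagger])$ has rank $4g^2-1$, which is the largest possible value. It is thus a Zariski open condition on $u$, defined over $\QQ$ and invariant under scaling. It suffices to satisfy it in $\End(V)$.

In a symplectic basis, take $u=a+s$, where
\[
a=\begin{pmatrix}D&0\\0&-D\end{pmatrix},\qquad s=\begin{pmatrix}G&H\\0&G^t\end{pmatrix}.
\]
Here $D=\operatorname{diag}(1,\dots,g)$, all entries of $G$ are $1$, and $H$ is a non-zero skew-symmetric matrix, which exists because $g\geq2$. Then $u^\dagger=s-a$. A matrix that commutes with $a$ is diagonal. If it also commutes with $s$, then its $i$th and $j$th diagonal entries agree whenever $s_{ij}\neq0$, so it is scalar.
\end{proof}

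\begin{defi}\label{ring}
Fix $u$ as in Proposition~\ref{generic}, and choose a line bundle $M$ on $C\times C$ that induces $u$ as a correspondence. Let $\Delta$ be the diagonal of $C\times C$ and let $X=C^3$. For a line bundle $N$ of large degree on $C$, the line bundle
\[
\pr_{12}^*\OO(\Delta)\otimes\pr_{13}^*\OO(\Delta)\otimes\pr_{23}^*M\otimes(N\boxtimes N\boxtimes N)
\]
on $X$ is ample. Let $L$ be a power of it that gives a projectively normal embedding. Define $R$ to be the completion of $\bigoplus_{n\geq0}\H^0(X,L^n)$ at its irrelevant ideal, and define $T$ to be the complement of the vertex in the spectrum of this graded ring.
\end{defi}

The ring $R$ is a normal domain of dimension $4$ with an isolated singularity. The variety $T$ is the $\mathbb{G}_m$-torsor over $X$ associated with $L$, and there is a natural map $R^\circ\to T$. None of these objects depends on $\ell$.

Let $V_1,V_2,V_3\subseteq\H^1(X,\QQ_\ell)\otimes\CC$ be the three copies of $V\otimes\CC$. For $i<j$, let $c_{ij}\in V_i\otimes V_j$ be the corresponding K\"unneth component of $c_1(L)$.

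\begin{prop}\label{stabilizer}
The tensors $c_{12}$ and $c_{13}$ are non-degenerate. If symplectic automorphisms $\gamma_i$ of $V_i$ satisfy $(\gamma_i\otimes\gamma_j)(c_{ij})=c_{ij}$ for all $i<j$, then $\gamma_1=\pm1$.
\end{prop}
\begin{proof}
Identify $V\otimes V$ with $\End(V)$ by means of the symplectic form. Then $\gamma_i\otimes\gamma_j$ acts by $w\mapsto\gamma_jw\gamma_i^{-1}$. The tensors $c_{12}$ and $c_{13}$ become non-zero multiples of the identity, and $c_{23}$ becomes a non-zero multiple of $u$ or $u^\dagger$, depending on conventions. Hence $\gamma_1=\gamma_2=\gamma_3$, and this automorphism commutes with one of $u$ and $u^\dagger$. Being symplectic, it commutes with the other one too. It is therefore scalar, and so equal to $\pm1$.
\end{proof}

Let $\tilde C\to C$ be the maximal connected pro-$\ell$ Galois \'etale cover, and let $\Pi$ be its group. Then $\tilde X=\tilde C^3$ is a torsor on $X$ under $\Gamma=\Pi^3$.

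\begin{prop}\label{groups}
There is an exact sequence of pro-$\ell$ groups
\[
1\to\ZZ_\ell\to\tilde\Gamma\to\Gamma\to1
\]
and a $\tilde\Gamma$-torsor on $T$ whose associated $\Gamma$-torsor is $T\times_X\tilde X$, such that the maps
\[
\H^*(\Gamma,\ZZ/\ell^n)\to\H^*(X,\ZZ/\ell^n)\quad\text{and}\quad\H^*(\tilde\Gamma,\ZZ/\ell^n)\to\H^*(T,\ZZ/\ell^n)
\]
are isomorphisms for all $n$. In particular, $c_1(L)$ defines a class in $\H^2(\Gamma,\ZZ/\ell^n)$ that vanishes on $\tilde\Gamma$.
\end{prop}
\begin{proof}
We have $\H^1(\tilde C,\ZZ/\ell^n)=0$ by maximality. We also have $\H^2(\tilde C,\ZZ/\ell^n)=0$, because every curve in the tower has a further cover in the tower of degree divisible by $\ell^n$. By the K\"unneth formula, $\tilde X$ has no higher cohomology with these coefficients. The Hochschild--Serre spectral sequence gives the first isomorphism.

Let $T_1=T\times_X\tilde X$. By the Gysin sequence, $\H^i(T_1,\ZZ/\ell^n)$ is $\ZZ/\ell^n$ for $i=0,1$, compatibly with change of $n$, and it is zero for $i>1$. The maximal abelian pro-$\ell$ cover $\tilde T\to T_1$ therefore has group $\ZZ_\ell$, and $\H^*(\ZZ_\ell,\Lambda)\to\H^*(T_1,\Lambda)$ is an isomorphism. By d\'evissage and passage to the limit, the same holds with coefficients in any discrete $\ell$-primary representation of $\ZZ_\ell$. Taking the continuous functions $\ZZ_\ell\to\ZZ/\ell^n$ shows that $\tilde T$ has no higher cohomology with coefficients in $\ZZ/\ell^n$.

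The cover $\tilde T\to T_1$ is canonical, so $\tilde T$ is Galois over $T$. Its group is the required $\tilde\Gamma$, and Hochschild--Serre gives the second isomorphism. The last assertion holds because $L$ is trivial on $T$.
\end{proof}

\section{Singularities in characteristic zero}
The next proposition is the only place where Hodge theory enters. Its proof uses the Castelnuovo--de Franchis theorem in the following form~\cite{catanese}: if a space of holomorphic $1$-forms on a compact K\"ahler manifold has dimension at least $2$, and all wedge products of its elements vanish, then the forms are pulled back along a surjection with connected fibers onto a smooth projective curve.

\begin{prop}\label{hodge}
Let $E$ be a smooth connected projective threefold over $\CC$, and let
\[
\phi\colon\H^*(X,\QQ_\ell)\otimes\CC\to\H^*(E,\CC)
\]
be a homomorphism of graded $\CC$-algebras. If $\phi(c_1(L))$ is of type $(1,1)$, then $\phi$ is zero in degree $6$.
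\end{prop}
\begin{proof}
Suppose that $\phi$ is non-zero in degree $6$. By Poincar\'e duality on $X$, it is then injective.

We first show that, for each $i$, there is a surjection $b_i\colon E\to B_i$ onto a smooth projective curve with $\phi(V_i)\subseteq b_i^*\H^1(B_i,\CC)$. Identify $V_i$ with its image. There is a class $\eta\neq0$ such that $vw=\langle v,w\rangle\eta$ for all $v,w\in V_i$. Write $v=v'+v''$, with $v'$ a holomorphic and $v''$ an antiholomorphic $1$-form. Comparing components of type $(2,0)$ gives an identity of forms
\[
v'\wedge w'=\langle v,w\rangle\theta
\]
for a fixed holomorphic $2$-form $\theta$. Let $v_1,w_1,v_2,w_2$ be part of a symplectic basis. At a point where $\theta\neq0$, the covectors $v_1'$ and $w_1'$ are independent, and $v_2'$ has zero wedge product with both. So $v_2'$ vanishes at that point, contradicting $v_2'\wedge w_2'=\theta$. Thus $v'\wedge w'=0$ for all $v$ and $w$, and likewise $v''\wedge w''=0$.

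It follows that the kernels of $v\mapsto v'$ and $v\mapsto v''$ are isotropic, so both images have dimension at least $g\geq2$. By the Castelnuovo--de Franchis theorem, there are surjections $b\colon E\to B$ and $b^\sharp\colon E\to B^\sharp$ onto curves, with connected fibers, such that all $v'$ come from $B$ and all $v''$ come from $B^\sharp$.

Suppose that $(b,b^\sharp)\colon E\to B\times B^\sharp$ is surjective. It is then injective on cohomology, so $\langle v,w\rangle=0$ implies
\[
v'\otimes w''=w'\otimes v''\quad\text{in }\H^1(B,\CC)\otimes\H^1(B^\sharp,\CC).
\]
If $v$ is chosen with $v'\neq0$ and $v''\neq0$, this makes every $w\in v^\perp$ a multiple of $v$. That is impossible, since $\dim v^\perp=2g-1>1$. Hence the image of $(b,b^\sharp)$ is a curve, the two fibrations coincide, and we can take $b_i=b$.

Now let $\beta=(b_1,b_2,b_3)\colon E\to B_1\times B_2\times B_3$. The cohomology of $X$ is generated in degree $1$, so the image of $\phi$ lies in that of $\beta^*$. Thus $\beta^*$ is non-zero in degree $6$, and hence injective. We may therefore write $\phi=\beta^*\psi$, where $\psi$ is an injective homomorphism of graded algebras with $\psi(V_i)\subseteq\H^1(B_i,\CC)$. Since $\beta^*$ is an injective morphism of Hodge structures, $\psi(c_1(L))$ is of type $(1,1)$, and so are its K\"unneth components $\psi(c_{ij})$.

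Let $\gamma_i$ be the Weil operator on $\H^1(B_i,\CC)$, which is $\sqrt{-1}$ on $\H^{1,0}$ and $-\sqrt{-1}$ on $\H^{0,1}$. It preserves the intersection form, and $\gamma_i\otimes\gamma_j$ fixes $\psi(c_{ij})$. Since $c_{12}$ and $c_{13}$ are non-degenerate, $\gamma_i$ preserves $\psi(V_i)$ for each $i$. Since $\psi$ is an injective ring homomorphism, the intersection form of $B_i$ restricts to a non-zero multiple of the symplectic form of $V_i$. Proposition~\ref{stabilizer} now shows that $\gamma_1$ acts on $\psi(V_1)$ as $\pm1$. This contradicts $\gamma_1^2=-1$.
\end{proof}

\begin{assu}
For the rest of this section, $B$ is an excellent, strictly henselian, normal local domain of dimension $4$ containing $\QQ$, and a $\tilde\Gamma$-torsor on $B^\circ$ is given. We fix a resolution $\pi\colon Y\to\spec B$ with reduced closed fiber $F$, and we set $Y^\circ=Y\setminus F$.
\end{assu}

\begin{prop}\label{unramified}
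The associated $\Gamma$-torsor on $Y^\circ$ extends to $Y$.
\end{prop}
\begin{proof}
Let $K$ be the fraction field of $B$, and let $\rho\colon G_K\to\Pi$ be one of the three components of the homomorphism that the torsor defines on the absolute Galois group. By purity of the branch locus, it suffices to show that $\rho$ kills an inertia group $I\subseteq G_K$ of each component of $F$. As the residue characteristic is zero, $I$ is procyclic.

Suppose that $\rho(I)$ is topologically generated by an element $\sigma\neq1$. Choose an open normal subgroup $\Pi_0\subseteq\Pi$ not containing $\sigma$, and let $\Pi'$ be generated by $\Pi_0$ and $\sigma$. Then $\Pi'/\Pi_0$ is a non-trivial cyclic group generated by $\sigma$, so $\sigma$ is non-zero in the abelianization of $\Pi'$. This abelianization is a free $\ZZ_\ell$-module, since $\Pi'$ is the pro-$\ell$ fundamental group of a smooth projective curve. Hence there is a continuous homomorphism $\lambda\colon\Pi'\to\ZZ_\ell$ with $\lambda(\sigma)\neq0$.

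Let $K'$ be the fixed field of $\rho^{-1}(\Pi')$, and let $B'$ be the normalization of $B$ in $K'$. It is local, because $B$ is henselian. Choose a resolution $Y'$ of $B'$ that dominates the normalization of $Y$ in $K'$, and let $F'$ be its reduced closed fiber. The character $\lambda\rho$ defines a $\ZZ_\ell$-torsor on $Y'\setminus F'$. It is non-trivial on $I$, which is an inertia group of a component of $F'$. Its residues $m_E\in\ZZ_\ell$ along the components $E$ of $F'$ are therefore not all zero. By (B) and the exact sequence
\[
\H^1(Y'\setminus F',\ZZ/\ell^n)\to\H^2_{F'}(Y',\ZZ/\ell^n)\to\H^2(Y',\ZZ/\ell^n),
\]
we have $\sum m_E\cl(E)=0$ in $\H^2(Y',\ZZ/\ell^n)$ for all $n$. Thus $\sum m_E(E\cdot Z)=0$ in $\ZZ_\ell$ for every curve $Z\subseteq F'$. By (D), this system of linear equations with integer coefficients has no non-zero solution over $\QQ$. It therefore has none over $\QQ_\ell$, which is a contradiction.
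\end{proof}

\begin{theo}\label{charzero}
The map $\H^7(\tilde\Gamma,\Lambda)\to\H^7(B^\circ,\Lambda)$ is zero.
\end{theo}
\begin{proof}
By Proposition~\ref{unramified}, there is a commutative square of topoi
\[
\begin{matrix}
Y^\circ&\overset{\tilde r}{\longrightarrow}&B\tilde\Gamma\\[2pt]
{\scriptstyle j}\big\downarrow\phantom{\scriptstyle j}&&\phantom{\scriptstyle h}\big\downarrow{\scriptstyle h}\\[2pt]
Y&\overset{r}{\longrightarrow}&B\Gamma .
\end{matrix}
\]

\emph{Step 1: every class in $r^*\H^6(\Gamma,\Lambda)$ vanishes on every component $E$ of $F$.}
The component $E$ is a smooth projective threefold over an algebraically closed field of characteristic zero. By Proposition~\ref{groups}, the map $r$ induces a homomorphism of graded rings
\[
\phi\colon\H^*(X,\ZZ_\ell)\to\H^*(E,\ZZ_\ell).
\]
For each $n$, the class $r^*c_1(L)\in\H^2(Y,\ZZ/\ell^n)$ vanishes on $Y^\circ$. By (B), it is a combination of classes of divisors. Restricting to $E$ and passing to the limit, we see that $\phi(c_1(L))$ lies in $\NS(E)\otimes\ZZ_\ell$.

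The variety $E$ can be defined over an algebraically closed subfield that embeds in $\CC$. Neither its cohomology ring nor its N\'eron--Severi group changes under extension of algebraically closed fields. So Proposition~\ref{hodge} applies to $\phi\otimes\CC$. As $\H^6(E,\ZZ_\ell)$ is torsion-free, $\phi$ is zero in degree $6$. Finally, $\H^6(X,\ZZ_\ell)$ surjects onto $\H^6(X,\Lambda)=\H^6(\Gamma,\Lambda)$, which proves the claim.

\emph{Step 2: $\tilde r^*\omega=0$ for every $\omega\in\H^7(\tilde\Gamma,\Lambda)$.}
The kernel of $\tilde\Gamma\to\Gamma$ is $\ZZ_\ell$. Its cohomology is $\Lambda$ in degrees $0$ and $1$ and zero otherwise, and the pro-$\ell$ group $\Gamma$ acts trivially on these groups. So there is a distinguished triangle
\[
\Lambda\to Rh_*\Lambda\to\Lambda[-1]
\]
on $B\Gamma$. Let $\eta\in\H^6(\Gamma,\Lambda)$ be the image of $\omega$ under its second map. Writing $i\colon F\to Y$ for the inclusion, we also have the triangle
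\[
\Lambda\to Rj_*\Lambda\to i_*Ri^!\Lambda[1]
\]
on $Y$. The identity of $\Lambda$ and the base change map $r^*Rh_*\Lambda\to Rj_*\Lambda$ extend to a morphism from the pullback of the first triangle to the second. Its third component is given by a class $\xi\in\H^2_F(Y,\Lambda)$. Thus the boundary of $\tilde r^*\omega$ in $\H^8_F(Y,\Lambda)$ is $\pm\xi\cdot r^*\eta$.

By (B), the class $\xi$ is a combination of the classes $\cl(E)$. The product $\cl(E)\cdot r^*\eta$ depends only on the restriction of $r^*\eta$ to $E$, so it is zero by Step~1. Hence $\tilde r^*\omega$ comes from $\H^7(Y,\Lambda)$. By proper base change this group equals $\H^7(F,\Lambda)$, which is zero because $\dim F=3$.

\emph{Step 3: $\H^7(B^\circ,\Lambda)\to\H^7(Y^\circ,\Lambda)$ is injective.}
Since $B$ is normal, $\pi_*\Lambda=\Lambda$. By the Leray spectral sequence, it is enough to show that $\H^a(B^\circ,R^b\pi_*\Lambda)=0$ when $a+b=6$ and $b>0$. The sheaf $R^b\pi_*\Lambda$ is supported on the closed set $Z_b\subseteq\spec B$ over which the fibers of $\pi$ have dimension at least $b/2$. The preimage of $Z_b$ is a proper closed subset of $Y$, so it has dimension at most $3$. Hence $\dim Z_b\leq3-b/2$. By (C), the group in question vanishes for $a>5-b$, as required.
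\end{proof}

\section{Lifting supports}
\begin{theo}\label{maintheo}
Let $R$ be the ring of Definition~\ref{ring}, and let $S$ be a complete local ring with residue characteristic $p$. If there is a finite homomorphism $R\to(S/pS)_\red$, then $\dim S\leq4$.
\end{theo}
\begin{proof}
Since $\dim S/pS\leq4$, we have $\dim S\leq5$. Suppose that $\dim S=5$. After dividing by a minimal prime and normalizing, we may assume that $S$ is a complete normal local domain of dimension $5$ in which $p\neq0$. The homomorphism from $R$ identifies the residue field of $S$ with $k$, and this identification lifts to a homomorphism $W\to S$.

Choose sections $t_0,\dots,t_3\in\H^0(X,L)$ without a common zero, and lift their images in $(S/pS)_\red$ to $S$. This defines a finite injective homomorphism
\[
A=W[[t_0,\dots,t_3]]\to S.
\]
Let $\nu\colon S^\circ\to A^\circ$ be the induced map and let $n$ be its degree. We now choose the prime $\ell\neq p$ so that it does not divide $n$. Set $U_0=S^\circ\cap V(p)$ and $V_0=A^\circ\cap V(p)$. By construction, the two composite maps
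\begin{equation}\label{maps}
(U_0)_\red\to R^\circ\to T\to\AA^4_k\setminus\{0\}\quad\text{and}\quad
(U_0)_\red\to V_0\to\AA^4_k\setminus\{0\}
\end{equation}
are equal.

Let $\omega_0\in\H^7(\AA^4_k\setminus\{0\},\Lambda)$ be the class whose boundary is the class of the origin. By (B), its restriction to $V_0$ is non-zero. By Proposition~\ref{groups}, its pullback to $T$ is a class $\omega\in\H^7(\tilde\Gamma,\Lambda)$.

Pull the $\tilde\Gamma$-torsor on $T$ back to $(U_0)_\red$; this is the same as a torsor on $U_0$. By (A), for each finite quotient $G$ of $\tilde\Gamma$, the resulting $G$-torsor extends to a neighborhood $U_G$ of $U_0$ in $S^\circ$. These extensions are compatible after shrinking. The complement of such a neighborhood in $S^\circ$ is closed and does not meet $V(p)$, so it is a finite set of closed points of $S^\circ$, all of residue characteristic zero. Choose $G$ so that $\omega$ comes from $\H^7(G,\Lambda)$. We obtain a class $\omega_G\in\H^7(U_G,\Lambda)$, and by \eqref{maps},
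\begin{equation}\label{special}
\omega_G|_{U_0}=\nu^*(\omega_0|_{V_0}).
\end{equation}
After shrinking $U_G$, we may assume that $U_G=\nu^{-1}(A^\circ\setminus\Sigma)$, where $\Sigma$ is a finite set of closed points of $A^\circ$ outside $V_0$.

Let $x$ be a point of $S^\circ$ over $\Sigma$, and let $B$ be a strict henselization of $S$ at $x$. This is a normal local domain of dimension $4$ containing $\QQ$, and it is excellent~\cite{greco}. The image of $B^\circ$ contains no closed point of $S^\circ$, so it lies in every neighborhood of $U_0$. The extended torsors therefore pull back to a $\tilde\Gamma$-torsor on $B^\circ$, and $\omega_G|_{B^\circ}$ is the image of $\omega$. Theorem~\ref{charzero} gives
\begin{equation}\label{generic0}
\omega_G|_{B^\circ}=0.
\end{equation}

Since $A$ is normal, the constant sheaf $\Lambda$ on $A^\circ$ is the direct image of its restriction to the generic point. The trace at the generic point thus extends to a morphism $\Tr\colon\nu_*\Lambda\to\Lambda$, whose composite with $\Lambda\to\nu_*\Lambda$ is multiplication by $n$. Consider
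\[
\tau=\Tr(\omega_G)\in\H^7(A^\circ\setminus\Sigma,\Lambda).
\]
The functor $\nu_*$ commutes with base change, so \eqref{special} shows that
\[
\tau|_{V_0}=n\,\omega_0|_{V_0}\neq0 .
\]

On the other hand, let $y\in\Sigma$ and let $A'$ be a strict henselization of $A$ at $y$. The ring $S\otimes_AA'$ is a finite product of rings $B$ as above. By \eqref{generic0}, the class $\tau$ vanishes on $A'^\circ$. By (B), the local cohomology sheaves of $\Lambda$ along $y$ vanish outside degree $8$, so $\H^8_y(A^\circ,\Lambda)$ embeds in $\H^7(A'^\circ,\Lambda)$. The exact sequence
\[
\H^7(A^\circ,\Lambda)\to\H^7(A^\circ\setminus\Sigma,\Lambda)\to\bigoplus_{y\in\Sigma}\H^8_y(A^\circ,\Lambda)
\]
now shows that $\tau$ extends to $A^\circ$. But $A$ is strictly henselian and regular of dimension $5$, so $\H^7(A^\circ,\Lambda)=0$ by (B). Hence $\tau=0$, a contradiction.
\end{proof}

\begin{theo}\label{lifting}
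For every prime $p$ and every $d\geq4$, there are a power series ring $(Q,\mmm)$ over $W$, an element $f\in\mmm\setminus\mmm^2$ and a prime ideal $P\ni f$ with $\dim Q/P=d$, such that every $Q$-module $N$ satisfies
\[
\supp(N/fN)\subseteq V(P)\quad\Longrightarrow\quad\dim N\leq d.
\]
In particular, no $Q/(f)$-module with support $V(P)$ lifts to $Q$. One can take $f=p$. If $d\geq5$, one can instead choose $f$ so that $Q/(f)$ is a ramified regular local ring of mixed characteristic.
\end{theo}
\begin{proof}
Write $R$ as a quotient of $W[[x]]$, where $x=x_1,\dots,x_m$, and let $z=z_1,\dots,z_{d-4}$ be further variables. For the first case, take $Q=W[[x,z]]$ and $f=p$. For the second, take $Q=W[[x,y,z]]$ and $f=p-yz_1$. In both cases, let $P$ be the kernel of the natural surjection $Q\to R[[z]]$, which in the second case sends $y$ to zero.

Let $N\neq0$ satisfy the hypothesis, and set $S=Q/(\operatorname{Ann}N+(z))$. In $S$ we have $f=p$, so $(S/pS)_\red$ is a quotient of $Q/(P+(z))=R$. Theorem~\ref{maintheo} gives $\dim S\leq4$, and hence $\dim N\leq4+(d-4)=d$. A lift of a module with support $V(P)$ would have dimension $d+1$.
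\end{proof}

\begin{rema}\label{grothendieck}
Neither complexes nor rational coefficients help. With $Q$, $f$ and $P$ as in Theorem~\ref{lifting}, let $\YYY\subseteq\spec Q$ be specialization-closed with $\YYY\cap V(f)\subseteq V(P)$. Let $K$ be a bounded complex of finitely generated free $Q$-modules with support in $\YYY$. By the theorem, the homology of $K$ has dimension at most $d$, so $K_P$ has homology of finite length. The complex $(K/fK)_P$ is quasi-isomorphic to the cone of multiplication by $f$ on $K_P$, and therefore has Euler characteristic zero.

Thus reduction modulo $f$ maps the rational Grothendieck group of such complexes into the subspace of classes with multiplicity zero at $P$. No class with non-zero multiplicity at $P$ lifts. For $f=p$, this includes all images of the class of $Q/P$ under powers of the Frobenius functor.
\end{rema}

\begin{rema}\label{projective}
Embed $X$ in $\mathbb{P}^m_k$ by $L$, and let $O$ be the ring of integers in a finite extension of $W[1/p]$. Then no closed subscheme of $\mathbb{P}^m_O$ that is flat over $O$ has a special fiber with underlying set $X$. Indeed, the homogeneous coordinate ring of such a subscheme, completed at the closed point of its vertex, would be a ring $S$ of dimension $5$ with $(S/pS)_\red=R$. In particular, no positive multiple of the cycle $[X]$ is the specialization of an effective cycle in characteristic zero.
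\end{rema}

\section{Frobenius and dimension two}
\begin{assu}
In this section, $Q=W[[x_1,\dots,x_m]]$ and $f=p$.
\end{assu}

\begin{theo}\label{surfaces}
If $P$ is a prime of $Q$ containing $p$ and $\dim Q/P\leq2$, then some $Q/(p)$-module with support $V(P)$ lifts to $Q$.
\end{theo}
\begin{proof}
Let $R_0$ be the normalization of $Q/P$. If $R_0$ is regular, then it is a power series ring over $k$. The corresponding power series ring over $W$ becomes a finite $Q$-algebra once the images of the $x_i$ are lifted, and it lifts the module $R_0$.

Otherwise, $R_0$ is a two-dimensional isolated singularity. By~\cite[Theorem~3.8]{artin}, it is the completed local ring of a normal affine surface over $k$ at a closed point. Take a projective resolution $Y$ of that surface such that the fiber over the point is supported on a simple normal crossing divisor $E$. Choose an effective divisor $D$ with support $E$ such that $\OO(-D)$ is relatively ample near the fiber. Let $\widehat Y$ be the formal completion of $Y$ along $E$. By the theorem on formal functions and Serre vanishing, $\H^0(\widehat Y,\OO)=R_0$, and $\H^1(\widehat Y,\OO(-aD))=0$ for some $a>0$.

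The curve $E$ has an open neighborhood $Y'$ in $Y$ that is a union of two affine open sets. The obstructions to lifting the pair $(Y',E)$ lie in the second cohomology group of the logarithmic tangent sheaf of $Y'$, which is zero. So $Y'$ lifts to a smooth $p$-adic formal scheme over $W$, together with each component of $E$. Let $\mathcal{Y}$ be the completion of this lift along $E$, and let $\mathcal{D}$ be the resulting lift of $D$. The formal scheme $\mathcal{Y}$ is Noetherian and flat over $W$, and its reduction modulo $p$ is $\widehat Y$.

The \v{C}ech complex of $\OO(-a\mathcal{D})$ for the two affine open sets is a single map between $p$-adically complete modules without $p$-torsion. This map is surjective modulo $p$, and hence surjective. It follows that every section of $\OO(-aD)$ on $\widehat Y$ lifts to a function on $\mathcal{Y}$. The $x_i$ vanish along $E$, so for large $e$ the powers $x_i^{p^e}$ are such sections.

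Set $S=\H^0(\mathcal{Y},\OO)$. Define a homomorphism $Q\to S$ by using the $e$th power of the Frobenius automorphism on $W$ and by sending $x_i$ to a lift of $x_i^{p^e}$. Modulo $p$, this is the natural map $Q\to R_0$ followed by the $e$th power of the Frobenius of $R_0$. The maximal ideal of $Q$ generates an ideal of definition of $\mathcal{Y}$, and $E$ is proper. Hence $\mathcal{Y}$ is proper over $\spf Q$, and $S$ is a finite $Q$-module~\cite[Th\'eor\`eme~3.4.2]{ega}. The element $p$ is a non-zerodivisor on $S$, and $S/pS$ is a subring of $R_0$. The annihilator of $S/pS$ in $Q$ is therefore $P$, and $S$ is the required lift.
\end{proof}

\begin{rema}
For lifting from $k$ to $W$, Theorems~\ref{lifting} and~\ref{surfaces} decide \eqref{problem} in every dimension except $3$. The proof of Theorem~\ref{maintheo} requires the top cohomology class of the punctured spectrum to come from a fundamental group and to vanish on all singularities of the same dimension in characteristic zero. I do not know a three-dimensional singularity with this property.
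\end{rema}

\end{document}
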